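# Collective Metrical Task Systems with Congestion: Tight Bounds for Online Metric Allocation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A team of $k$ agents moves in a metric space with $n$ points. At each step, every point announces a convex function of the number of agents it hosts, and the team pays these functions plus the distance it travels. The model contains metrical task systems, the $k$-server problem, and teams with changing capacity constraints. Its fractional version is the metric allocation problem of Bansal and Coester, who solved it on weighted stars and left general metrics open. We prove that the competitive ratio is $\Theta(\log^2 n)$ on worst-case metrics and $\Theta(\log n)$ on every ultrametric, for every $k$. The best previous bound independent of $k$ on general metrics was $O(n)$. For indivisible agents, our algorithm uses polynomially many arithmetic operations per request and $3\log n+6$ random bits in total, whatever the size of the team and the number of requests.

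## 1 Introduction

Cosson and Massoulié [12] showed that a team of $n^2$ deterministic agents can be $O(\log^2 n)$-competitive in any metrical task system (MTS) with $n$ states. Their agents do not interfere with one another, so the cost of the team is linear in the number of agents at each point. This is rarely true of a real team. A machine slows down when it is crowded, a site has a capacity, and a job may need several workers at once. Capacity constraints are one of the directions left open in [12].

Such interactions also explain why two central problems, MTS and $k$-server, have required separate algorithms. An MTS request pushes agents away from a point, whereas a $k$-server request asks for one agent and has no use for a second. Bansal and Coester [4] proposed a model that covers both, and asked how well it can be solved on general metrics. This paper answers their question.

*Metric allocation.* Let $(X,d)$ be a metric space with $n\ge2$ points. An *allocation* is a vector $x\in\mathbb R_+^X$ of total mass $k$. The request at time $t$ is a function $c_t(x)=\sum_{\rho\in X}c_{t,\rho}(x_\rho)$, where each $c_{t,\rho}:[0,k]\to[0,\infty]$ is convex and some allocation has finite cost. The functions need not be monotone. After seeing $c_t$, the algorithm chooses an allocation $x(t)$. Its cost is $\mathrm{Cost}(x)=\mathrm{Serv}(x)+\mathrm{Move}(x)$, where
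$$\mathrm{Serv}(x)=\sum_{t\ge1}c_t(x(t)),\qquad \mathrm{Move}(x)=\sum_{t\ge1}\mathrm{OT}(x(t-1),x(t)),$$
and $\mathrm{OT}$ is the optimal transport cost. It is compared with offline trajectories $y(\cdot)$ such that $y(0)=x(0)$.

*Collective task systems with congestion.* In this variant, $k$ is an integer and all allocations are integral. The cost functions are convex on $\{0,\dots,k\}$, and we extend them to $[0,k]$ by linear interpolation. Requests are fixed independently of the algorithm's random bits.

### 1.1 Main contributions

Our main result is a bound that does not depend on $k$. Throughout, $C$ denotes an absolute constant.

**Theorem 1.1** (Section 3). *For every $n$-point metric and every $\epsilon>0$, there is a deterministic online algorithm for metric allocation such that, for every request sequence and every trajectory $y(\cdot)$,*
$$\mathrm{Cost}(x)\le 3\,\mathrm{Serv}(y)+C\log^2 n\cdot \mathrm{Move}(y)+\epsilon .$$
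*On ultrametrics, $\log^2 n$ can be replaced by $\log n$.*

Weighted stars are within a constant factor of ultrametrics, so the last statement contains the $O(\log n)$ bound of [4]. Indivisible agents achieve the same guarantee with very little randomness.

**Theorem 1.2** (Sections 2 and 3). *For every $n$-point metric, every team size $k$ and every $\epsilon>0$, there is an online algorithm for collective task systems with congestion that draws at most $3\log n+6$ random bits and satisfies, for every integral trajectory $y(\cdot)$,*
$$\mathbb E\,\mathrm{Cost}\le C\,\mathrm{Serv}(y)+C\log^2 n\cdot\mathrm{Move}(y)+\epsilon .$$
*On ultrametrics, $\log^2n$ can be replaced by $\log n$. Request $t$ takes $\mathrm{poly}(n,k,\log(tW/\epsilon))$ arithmetic operations, where $W\ge\epsilon$ bounds the distances and the finite costs.*

We count operations on real numbers, including square roots and logarithms, and we do not analyze bit precision. Known lower bounds for MTS show that both theorems are tight.

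**Proposition 1.3** (Section 4). *For every $k$, both problems have randomized competitive ratio $\Omega(\log n)$ on all $n$-point metrics and $\Omega(\log^2n)$ on some. For indivisible agents, a ratio of $O(\log^2n)$ requires $\log n-O(\log\log n)$ random bits.*

### 1.2 Other applications

Take $c_{t,\rho}$ to be zero on an interval and infinite elsewhere. Theorem 1.2 then says that a team can respect arbitrary time-varying lower and upper limits at every point, with no violation, at $O(\log^2 n)$ times the optimal travel cost. The limits can be combined with linear tasks and with convex delays.

Linear costs recover the optimal bound for MTS. The constraint $x_\rho\ge1$ gives an $O(\log^2n)$-competitive $k$-server algorithm with polynomially many operations per request and a negligible additive constant. This ratio improves on the $O(\log^2k\log n)$ of the polynomial-time algorithm in [10] when $\log^2k\gg\log n$. Section 4.1 extends the theorems to clients that can be served from a distance.

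### 1.3 Related works

MTS was introduced in [5], where the deterministic ratio was shown to be $2n-1$. The worst-case randomized ratio is $\Theta(\log^2n)$ [6, 7, 11]. Barely random algorithms go back to [19]. They were obtained for MTS in [12] and for $k$-server in [10].

Allocation problems first arose as subroutines for $k$-server [13, 3, 2], with guarantees that depend on $k$. Bansal and Coester [4] studied the limit $k\to\infty$. They identified its main difficulty: the requests have no intrinsic origin or scale, since an adversary can hide a $k$-server instance in an arbitrarily small region of the simplex and then move that region. They proved an $O(\log n)$ bound on weighted stars, and showed that non-convex costs force a deterministic ratio of $\Omega(n)$. For general metrics, the best bound we know of is the $O(n)$ that follows from convex function chasing [1, 20].

The closest work in method is OpenAI's $O(\log^2k)$ bound for randomized $k$-server [16]. It contains an $O(\log k)$ allocation theorem on trees for covering requests, and Section 3 follows the architecture of that theorem. Specifically, [16] already uses:

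- a probability law for the offline solution;
- superadditive functionals of subtree counts, with a parameter that varies down the tree;
- estimates that are refreshed lazily;
- a separate rule for a dominant child.

For $k$-server itself, the ratio in [16] is better than ours. It is unbounded as $k\to\infty$, however, and the efficient version [17] has an additive constant that may be enormous.

Two ingredients are new here. First, we build the allocation around the expected median of three samples. This makes it invariant under translation and scaling, treats upper and lower constraints symmetrically, and removes all dependence on $k$. Second, we replace the minimax argument over whole request sequences by one small game per request, which yields an efficient algorithm.

Several tools come from elsewhere. The per-request game is a form of defensive forecasting [21], and we solve it in the manner of [18]. Expected minima of independent copies are known as risk measures [9], and the score $S$ below is the continuous ranked probability score [15]. Our potential for shares is a relative of the conditional entropy of [11]. The rounding in Section 2 combines a superadditive map from [8], hysteresis as in [12, 10], and the balanced rounding of [2].

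### 1.4 Notations, definitions, and preliminaries

The logarithm $\log$ is in base 2, and $a_+=\max(a,0)$. We use the convention $0\cdot\infty=0$.

An *HST* is a rooted tree $T$ with leaf set $X$ and the following properties. Each internal node $u$ has a set $\mathcal C(u)$ of at least two children. The edges from $u$ to its children all have length $w_u$, and $w_i\le w_u/32$ for each internal child $i$.

We write $n_v$ for the number of leaves below a node $v$, and $x_v$ for their total mass. On $T$, the transport cost is
$$\|x-x'\|_T=\sum_u w_u\sum_{i\in\mathcal C(u)}|x_i-x'_i|.$$
Sums over $u$ always range over internal nodes. On an HST we allow more general requests $c(x)=\sum_vc_v(x_v)$, with a convex function at every non-root node.

Let $D_v\ge0$ with $D_{\rm root}=0$, and let $0\le A\le16$. We will often use the implication
$$\forall u:\ \sum_{i\in\mathcal C(u)}D_i\le A D_u+J_u\quad\Longrightarrow\quad\sum_uw_u\sum_{i\in\mathcal C(u)}D_i\le2\sum_uw_uJ_u .\tag{1}$$
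It holds because $\sum_uw_uD_u\le\frac1{32}\sum_uw_u\sum_{i\in\mathcal C(u)}D_i$.

**Paper outline.** Section 2 reduces both problems to fractional allocation on an HST. Section 3 solves that problem. Section 4 gives extensions, lower bounds and open directions.

## 2 Barely random strategies for allocation

### 2.1 From general metrics to a few trees

Every ultrametric is within a constant factor of an HST: round its distances up to powers of 32 and suppress nodes with one child. For general metrics we use the theorem of [14], in its polynomial-time derandomized form (see also [22]). It gives a distribution over ultrametrics $d_T\ge d$ with $\mathbb E\,d_T\le O(\log n)\,d$.

**Lemma 2.1.** *There are HSTs $T_1,\dots,T_N$, with $N<2n^2$ a power of two, such that every $d_{T_a}\ge d$ and $\frac1N\sum_ad_{T_a}\le O(\log n)\,d$.*

*Proof.* By Carathéodory's theorem, we may assume that the distribution has at most $n^2$ trees, with probabilities $\omega_a$. Let $N\in[n^2,2n^2)$ be a power of two. Since $\sum_a\lfloor2N\omega_a\rfloor\ge N$, we can pick $N$ trees while using tree $a$ at most $2N\omega_a$ times. This at most doubles the expected distances. ∎

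Applying the lemma along an optimal transport plan gives
$$\mathrm{OT}(x,x')\le\|x-x'\|_{T_a},\qquad \frac1N\sum_a\|x-x'\|_{T_a}\le O(\log n)\,\mathrm{OT}(x,x').\tag{2}$$

### 2.2 From fractional allocations to a few integral ones

**Proposition 2.2.** *Let $T$ be an HST and let $K\ge16n$ be an integer. Any trajectory $x(\cdot)$ with $x(0)$ integral can be converted, online and deterministically, into $K$ integral trajectories $X^1,\dots,X^K$ that start at $x(0)$ and have two properties:*

1. *Their average movement is $O(1)\cdot\mathrm{Move}(x)$.*
2. *For every $t$, every node $v$, and every nonnegative $c$ that is linear between consecutive integers, $\frac1K\sum_jc(X^j_v(t))\le2c(x_v(t))$.*

*Proof.* We write $\Delta$ for the change of a quantity during one step.

*Envelopes.* For each node $v$, keep a value $\xi_v\in\frac1K\mathbb Z$, initially $x_v(0)$. Whenever $|\xi_v-x_v|>1/K$, reset it to a grid point nearest to $x_v$. If the gap before a reset is $g$, then $\xi_v$ jumps by at most $3g/2$, while $x_v$ has moved by at least $g/2$ since the previous reset or the start. So the total variation of $\xi_v$ is at most three times that of $x_v$.

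Let $N_v<2n$ be the number of nodes in the subtree of $v$, and put $z_v^\pm=\xi_v\pm(2N_v-1)/K$. Then $\pm(z_v^\pm-x_v)\in[(2N_v-2)/K,\,2N_v/K]$. Since $N_u=1+\sum_{i\in\mathcal C(u)}N_i$, we obtain
$$\sum_iz_i^+\le z_u^+,\qquad \sum_iz_i^-\ge z_u^-,\qquad z_v^-\le x_v\le z_v^+\le z_v^-+\tfrac12 .$$

Let $\varphi(s)=\lfloor s\rfloor+(2(s-\lfloor s\rfloor)-1)_+$. This function is nondecreasing and 2-Lipschitz, and it preserves the grid.

It is also superadditive. To see this, take $f,f'\in[0,1)$. If $f+f'<1$, then one of $\varphi(f),\varphi(f')$ is zero. Otherwise $\varphi(f+f')=\max(1,2f+2f'-2)\ge\varphi(f)+\varphi(f')$. Consequently $\bar\varphi(s):=-\varphi(-s)=\varphi(s+\frac12)$ is subadditive.

Set $L_v=\varphi(z_v^+)$ and $U_v=\bar\varphi(z_v^-)$. Then
$$\varphi(x_v)\le L_v\le U_v\le\bar\varphi(x_v),\qquad\sum_iL_i\le L_u,\qquad U_u\le\sum_iU_i .$$
In particular, $L_v=U_v=x_v$ whenever $x_v$ is an integer.

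*A barely fractional allocation.* We maintain an allocation $\hat x$ on the grid with $\hat x_v\in[L_v,U_v]$, and update it from the root down. Given the new $\hat x_u$, first clip each old $\hat x_i$ to its new interval. Then correct the sum by moving coordinates in a single direction within their intervals. This is possible because $\sum_iL_i\le\hat x_u\le\sum_iU_i$.

The update satisfies $\sum_i|\Delta\hat x_i|\le|\Delta\hat x_u|+4\sum_i|\Delta\xi_i|$. By (1), $\mathrm{Move}(\hat x)\le24\,\mathrm{Move}(x)$.

Write $x_v=a+f$ with $a$ an integer and $f\in[0,1)$, and write $\hat x_v=a+\hat f$. The envelopes give $\hat f\in[0,1]$, $\hat f\le2f$ and $1-\hat f\le2(1-f)$. Hence $c(\hat x_v)\le2c(x_v)$.

*Integral allocations.* We keep the numbers $X^1_v,\dots,X^K_v$ *balanced*, meaning that they lie in $\{\lfloor\hat x_v\rfloor,\lceil\hat x_v\rceil\}$ and have average $\hat x_v$. This gives property 2. We again update from the root down.

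At a node $u$, consider the matrix $(X^j_i)$ with rows $j$ and columns $i\in\mathcal C(u)$. Its new row sums $X_u^j$ and new column sums $K\hat x_i$ are prescribed. Put
$$E=\sum_j|\Delta X^j_u|+K\sum_i|\Delta\hat x_i|.$$
Correct the row sums within the first column, and then the column sums within the first row. This changes the matrix by at most $2E$ in $\ell_1$. Negative entries are allowed at this intermediate stage.

Define the imbalance as $\sum_{i,j}\mathrm{dist}(X_i^j,[\lfloor\hat x_i\rfloor,\lceil\hat x_i\rceil])$. It is now at most $3E$, because the old column $i$ is within $K|\Delta\hat x_i|$ of a balanced column with the new sum.

While some column $i$ is unbalanced, take rows $j$ and $j'$ that hold its maximum and its minimum. These entries differ by at least two and lie strictly on opposite sides of $\hat x_i$. Row sums differ by at most one, so another column $i'$ has $X^{j'}_{i'}>X^j_{i'}$. Move one unit from $j$ to $j'$ in column $i$, and one unit from $j'$ to $j$ in column $i'$.

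This exchange preserves all row and column sums. It lowers the imbalance of column $i$ by at least one. By convexity, it does not raise the imbalance of column $i'$. Each exchange changes the matrix by 4, so the total change is at most $14E$. Applying (1) with $A=14$ bounds the average movement by $28\,\mathrm{Move}(\hat x)$. ∎

## 3 Potential function method for metric allocation

Fix an HST $T$. We first explain how to react to a *forecast* $\nu$, which is a finitely supported law for the offline allocation. The algorithm will then choose its own forecasts by solving a game.

For a distribution function $F$ on $[0,k]$, define the following integrals over $[0,k]$:
$$m(F)=\int(1-3F^2+2F^3),\quad b^-(F)=\int F(1-F)^2,\quad b^+(F)=\int F^2(1-F),\quad q(F)=\int F^2(1-F)^2 .$$
Note that $q\le\min(b^-,b^+)$. The *center* $m(F)$ is the expected median of three independent samples. The *spreads* $b^\pm(F)$ measure the two tails. We will keep each $x_v$ in an interval
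$$I_\lambda(F)=[\,m(F)-\lambda b^-(F),\ m(F)+\lambda b^+(F)\,],\qquad 2\le\lambda\le3 .$$

The following observation explains why $k$ disappears from the bound. A rare event changes the center only to second order, so the center can be tracked lazily at a precision proportional to the spread, however small the spread is. Rare events do change the spreads to first order. But the allocation depends on the spreads only through ratios among siblings, and polynomially small ratios can be ignored.

Let $\eta=1/(100\log n)$. At each internal node $u$, call one child with the most leaves *heavy*, and call the others *light*. For $i\in\mathcal C(u)$, put
$$\delta_i=n_i/n_u,\qquad\ell_i=\log(1/\delta_i),\qquad\kappa_i=\eta\ell_i .$$
For light $i$ we have $\delta_i\le\frac12$ and $\eta\le\kappa_i\le\frac1{100}$.

A *state* $\theta$ consists of two distribution functions $F_v,G_v$ for each node, and two numbers $\pi_i^\pm$ for each light node. In the initial state $\theta_0$, both $F_v$ and $G_v$ describe the point mass at $x_v(0)$, and $\pi_i^\pm=\delta_i^2$. We only consider states reachable from $\theta_0$ by the following update.

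> **Algorithm 1: the state $\theta[\nu]$ obtained from $\theta$ and a forecast $\nu$.**
>
> 1. For each $v$, set $F_v$ to the distribution function of $y_v$ under $y\sim\nu$.
> 2. If $|m(G_v)-m(F_v)|>\eta\,q(F_v)$, set $G_v\leftarrow F_v$.
> 3. For each $u$ and each sign, let $B_u^\pm=\sum_{i\in\mathcal C(u)}b^\pm(F_i)$. Let $r_i^\pm=b^\pm(F_i)/B_u^\pm$, with $r_i^\pm=0$ if $B_u^\pm=0$.
> 4. For each light $i$ and each sign, if $|\pi_i^\pm-r_i^\pm-\delta_i^2|>\kappa_i(r_i^\pm+\delta_i^2)$, set $\pi_i^\pm\leftarrow r_i^\pm+\delta_i^2$.

A state determines two probability vectors $p^\pm$ on each $\mathcal C(u)$, which we call *shares*. For light $i$, omitting the sign, set
$$\hat p_i=(1+10\kappa_i)\big(\pi_i-(1+\kappa_i)\delta_i^2\big)_+,\qquad p_i=\hat p_i\Big/\max\Big(1,\sum_{j\in\mathcal C(u)\text{ light}}\hat p_j\Big).$$
The heavy child receives the remaining share. The allocation $x(\theta)$ is defined from the root down by $x_{\rm root}=k$ and
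$$Z_u=x_u-\sum_{i\in\mathcal C(u)}m(G_i),\qquad x_i=m(G_i)+p_i^+(Z_u)_+-p_i^-(-Z_u)_+ .\tag{3}$$
Thus $\sum_ix_i=x_u$ and $x(\theta_0)=x(0)$.

**Theorem 3.1.** *On an HST, for every $\epsilon>0$, there is a deterministic online algorithm such that every trajectory $y(\cdot)$ satisfies*
$$\mathrm{Cost}(x)\le3\,\mathrm{Serv}(y)+O(\log n)\,\mathrm{Move}(y)+\epsilon .$$

The theorem rests on the following properties of Algorithm 1, which we prove in Section 3.1.

**Proposition 3.2.** *There is a potential $\Phi(\theta,y)\ge0$ of the form $\sum_v\phi_{\theta,v}(y_v)$, with $\Phi(\theta_0,x(0))=0$, that is $L$-Lipschitz in $y$ for $\|\cdot\|_T$, where $L=O(\log n)$. For every state $\theta$, forecast $\nu$ and request $c$, the vector $x(\theta[\nu])$ is an allocation, and*
$$c(x(\theta[\nu]))\le3\,\mathbb E_{y\sim\nu}\,c(y),\tag{4}$$
$$\|x(\theta[\nu])-x(\theta)\|_T\le\mathbb E_{y\sim\nu}\big[\Phi(\theta,y)-\Phi(\theta[\nu],y)\big].\tag{5}$$

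*Proof of Theorem 3.1.* The algorithm keeps a finite mixture $\Theta$ of states, initially $\theta_0$ alone. We define $x(\Theta)$ and $\Phi(\Theta,y)$ by averaging. The mixture $\Theta[\nu]$ is obtained by updating every state of $\Theta$.

Let $c$ be request number $t$, and put $\epsilon_t=\epsilon/(2t^2)$. For forecasts $\nu$ and allocations $y$ of finite cost, define
$$g(\nu,y)=\Phi(\Theta[\nu],y)-\Phi(\Theta,y)+\|x(\Theta[\nu])-x(\Theta)\|_T+c(x(\Theta[\nu]))-3c(y).$$
By (4), (5) and convexity, $\mathbb E_{y\sim\nu}\,g(\nu,y)\le0$.

We claim that there are finitely many forecasts $\nu_a$ and convex weights $\alpha_a$ such that
$$\sum_a\alpha_a\,g(\nu_a,y)\le\epsilon_t\qquad\text{for all }y\text{ with }c(y)<\infty .\tag{6}$$

Let $\gamma=\epsilon_t/6$. Partition the allocations of finite cost into finitely many cells of diameter at most $\gamma/L$. In each cell, choose a point whose cost is within $\gamma$ of the infimum on that cell. Call the resulting set $Y$.

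Consider the vectors $(g(\nu,y))_{y\in Y}$, as $\nu$ ranges over laws on $Y$. Suppose that their convex hull misses the open set $(-\infty,\gamma)^Y$. A separating hyperplane then gives a law $\mu$ on $Y$ with $\mathbb E_{y\sim\mu}\,g(\nu,y)\ge\gamma$ for all $\nu$. This fails for $\nu=\mu$.

Hence some convex combination is below $\gamma$ on all of $Y$. Passing from a point of $Y$ to another point of its cell increases $g$ by at most $2\gamma+3\gamma$. This proves (6).

The algorithm moves to $\Theta_t=\sum_a\alpha_a\Theta_{t-1}[\nu_a]$ and plays $x(t)=x(\Theta_t)$. Let $y(\cdot)$ be any trajectory of finite cost. By (6), convexity and the Lipschitz bound,
$$\|x(t)-x(t-1)\|_T+c_t(x(t))+\Phi(\Theta_t,y(t))-\Phi(\Theta_{t-1},y(t-1))\le3c_t(y(t))+L\|y(t)-y(t-1)\|_T+\epsilon_t .$$
Sum over $t$. The potential starts at zero and stays nonnegative, and $\sum_t\epsilon_t\le\epsilon$. ∎

*Proof of Theorems 1.1 and 1.2.* For Theorem 1.1, run Theorem 3.1 on each tree of Lemma 2.1 and play the average allocation. Convexity and (2) give the bound.

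For Theorem 1.2, take a power of two $K\in[16n,32n)$. Draw one of the $N$ trees, run Theorem 3.1 on it, and follow a uniformly random one of the $K$ trajectories of Proposition 2.2. The seed takes $NK<64n^3$ values. The rounding multiplies the cost by a constant, which we offset in the additive term by rescaling $\epsilon$. The running time is established in Section 3.2.

For an ultrametric, use a single HST in both cases. ∎

### 3.1 Proof of Proposition 3.2

Lemmas 3.3 to 3.5, which this proof uses, are stated and proved after it.

*The potential.* Let $h^-(z)=z(1-z)^2$ and $h^+(z)=z^2(1-z)$, so that $b^\pm(F)=\int h^\pm(F)$. Write $\chi_y(s)=\mathbf 1[y\le s]$, and set
$$S(F,y)=\int(F-\chi_y)^2,\qquad\beta^\pm(F,y)=\int\big[h^\pm(F)+(h^\pm)'(F)(\chi_y-F)\big].$$
On $[0,1]$ we have $|(h^\pm)'|\le1$ and $(h^\pm)''\le2$. The first bound shows that $\beta^\pm$ is 1-Lipschitz in $y$, and the same clearly holds for $S$. If $y$ has distribution function $F'$, then
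$$\mathbb E\,S(F,y)-\mathbb E\,S(F',y)=\|F-F'\|_2^2,\qquad\mathbb E\,\beta^\pm(F',y)=b^\pm(F'),\tag{7}$$
$$\mathbb E\,\beta^\pm(F,y)\ge b^\pm(F')-\|F-F'\|_2^2 .\tag{8}$$
Taking $F'=\chi_y$ in (8) gives $\beta^\pm\ge-S$.

For a vector $b$ indexed by $\mathcal C(u)$, with sum $B$, define
$$H_u(\pi,b)=\sum_{i\text{ light}}\frac1{\ell_i}\Big[(b_i+\delta_i^2B)\ln\frac2{\pi_i}+B\pi_i\Big].$$
This is a linear function of $b$, which we write as $\sum_{i\in\mathcal C(u)}a_i(\pi)b_i$. By Lemma 3.5(a), $0\le a_i(\pi)\le6$. The potential is
$$\Phi(\theta,y)=\frac{168}\eta\sum_uw_u\sum_{i\in\mathcal C(u)}\Big[S(G_i,y_i)+12\,S(F_i,y_i)+\sum_\pm a_i(\pi^\pm)\,\beta^\pm(F_i,y_i)\Big].$$
It is nonnegative because $\beta^\pm\ge-S$, and it vanishes at $(\theta_0,x(0))$. It is Lipschitz in $y$ with constant $25\cdot168/\eta=O(\log n)$.

*Service costs.* By Lemma 3.4, the new state has $x_v\in I_3(F_v)$ at every node. Lemma 3.3(b) then shows that $x$ is an allocation and that (4) holds.

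*Movement costs.* Primes refer to the state $\theta[\nu]$, and $b'^\pm$ is the vector $(b^\pm(F_i'))_{i\in\mathcal C(u)}$.

The map $\pi\mapsto\hat p$ is $1.1$-Lipschitz in $\ell_1$. The normalization is 2-Lipschitz, and adding the heavy coordinate at most doubles distances. Hence $\|p'-p\|_1\le5\|\pi'-\pi\|_1$ for each sign.

In (3), first change the centers and $Z_u$ while keeping the old shares, and then change the shares. Lemma 3.4 gives $(\pm Z_u')_+\le4B_u'^\pm$. We obtain $\sum_i|x_i'-x_i|\le|x_u'-x_u|+J_u$, where
$$J_u=2\sum_i|m(G_i')-m(G_i)|+20\sum_\pm B_u'^\pm\,\|\pi'^\pm-\pi^\pm\|_1 .$$
By Lemma 3.5(b), Lemma 3.5(c) and (7), we have $J_u\le\frac{84}\eta R_u$, where
$$R_u=\sum_i\mathbb E\big[S(G_i,y_i)-S(G_i',y_i)\big]+\sum_\pm\big[H_u(\pi^\pm,b'^\pm)-H_u(\pi'^\pm,b'^\pm)\big].$$
So (1) gives $\|x'-x\|_T\le\frac{168}\eta\sum_uw_uR_u$.

It remains to compare this with the expected drop of $\Phi$. By (7), the term $12S(F_i,y_i)$ drops in expectation by exactly $12\|F_i-F_i'\|_2^2$. By (7) and (8), for each sign,
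$$\mathbb E\big[a_i(\pi)\beta(F_i,y_i)-a_i(\pi')\beta(F_i',y_i)\big]\ge\big(a_i(\pi)-a_i(\pi')\big)\,b(F_i')-6\|F_i-F_i'\|_2^2 .$$
Summing over both signs, the quadratic terms cancel. The expected drop of $\Phi$ is therefore at least $\frac{168}\eta\sum_uw_uR_u$, which proves (5). ∎

**Lemma 3.3.** *Let $F_v$ be the distribution function of $y_v$ under a forecast.*

*(a) For $\lambda\in[2,3]$, the interval $I_\lambda(F_u)$ is contained in the Minkowski sum $\sum_{i\in\mathcal C(u)}I_\lambda(F_i)$.*

*(b) If $z\in I_3(F_v)$, then $z\in[0,k]$, and $c(z)\le3\,\mathbb E\,c(y_v)$ for every convex $c:[0,k]\to[0,\infty]$.*

*Proof.* Let $y^1,y^2,y^3$ be independent samples of the whole allocation. Expanding the polynomials shows that, for $j\in\{2,3\}$,
$$m(F_v)-j\,b^-(F_v)=\int(1-F_v)^j=\mathbb E\min_{a\le j}y_v^a,\qquad m(F_v)+j\,b^+(F_v)=\int(1-F_v^j)=\mathbb E\max_{a\le j}y_v^a .$$
Minima are superadditive and maxima are subadditive. This proves (a) for $\lambda\in\{2,3\}$. The general case follows because the endpoints are affine in $\lambda$.

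For (b), the point $z$ lies between $\mathbb E\min_ay_v^a$ and $\mathbb E\max_ay_v^a$. By Jensen's inequality and $c\ge0$, the value of $c$ at either endpoint is at most $\mathbb E\sum_{a\le3}c(y_v^a)$. By convexity, so is $c(z)$. ∎

**Lemma 3.4.** *Let $\lambda_v=3-\log n_v/\log n\in[2,3]$. After any update, $x_v\in I_{\lambda_v}(F_v)$ for all $v$, and $(\pm Z_u)_+\le4B_u^\pm$ for all $u$.*

*Proof.* At the root, the interval is $\{k\}$. Assume that $x_u\in I_\lambda(F_u)$, where $\lambda=\lambda_u$. Every child satisfies $\lambda_i=\lambda+100\eta\ell_i$.

Put $m_i=m(F_i)$ and $e_i=m(G_i)-m_i$. Step 2 of Algorithm 1 ensures that $|e_i|\le\eta\,b^\pm(F_i)$ for both signs.

The two signs of $Z_u$ are symmetric, so suppose that $z:=-Z_u\ge0$. Then $x_i\le m_i+e_i$, which gives the required upper bounds. For the lower bounds, we drop the superscript "$-$" and write $b_i=b^-(F_i)$ and $B=B_u^-$. Lemma 3.3(a) gives $x_u\ge\sum_i(m_i-\lambda b_i)$, that is,
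$$z\le\lambda B+\sum_ie_i\le(\lambda+\eta)B\le4B .\tag{9}$$
If $B=0$, then $x_i=m_i$ for all $i$ and we are done. So assume $B>0$.

For light $i$, step 4 ensures that
$$(1-\kappa_i)r_i-2\kappa_i\delta_i^2\le\pi_i-(1+\kappa_i)\delta_i^2\le(1+\kappa_i)r_i .$$
Using $\eta\le\kappa_i\le\frac1{100}$ and $\ell_i\delta_i\le1$, we get
$$(1+8\eta)\,r_i-3\eta\delta_i\le\hat p_i\le(1+12\kappa_i)\,r_i .\tag{10}$$

*Light children.* By (9) and (10),
$$m_i-x_i=p_iz-e_i\le\big[(1+12\kappa_i)(\lambda+\eta)+\eta\big]b_i\le(\lambda+40\kappa_i)\,b_i\le\lambda_ib_i .$$

*The heavy child.* Denote it by $*$, and let $P$ be the total share of the light children. If $P=1$, then $x_*=m_*+e_*$, which lies in the required interval.

Otherwise $p_i=\hat p_i$ for all light $i$. Let $B_0=B-b_*$ and $\delta=1-\delta_*$. Summing (10) over the light children gives
$$PB\ge(1+8\eta)B_0-3\eta\delta B\ge(1+5\eta)B_0-3\eta\delta\,b_*,\qquad Pb_*\le PB\le2B_0 .$$
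By the first inequality in (9), and since $2\le\lambda\le3$,
$$\begin{aligned}m_*-x_*=(1-P)z-e_*&\le\lambda(B-PB)-Pe_*+(1-P)\sum_{i\ne*}e_i\\&\le\lambda\,(b_*-5\eta B_0+3\eta\delta\,b_*)+2\eta B_0+\eta B_0\\&\le(\lambda+9\eta\delta)\,b_* .\end{aligned}$$
Finally, $\ell_*=\log\frac1{1-\delta}\ge\delta$, so $\lambda+9\eta\delta\le\lambda_*$. ∎

**Lemma 3.5.** *(a) In every state, $0\le a_i(\pi^\pm)\le6$.*

*(b) If $|m(G)-m(F)|>\eta\,q(F)$, then $|m(G)-m(F)|\le\frac{42}\eta\|G-F\|_2^2$.*

*(c) Fix a node $u$ and a sign. Suppose that step 4 turns $\pi$ into $\pi'$, and that the new spreads form a vector $b$ with sum $B$. Then $H_u(\pi,b)-H_u(\pi',b)\ge\frac\eta4B\,\|\pi'-\pi\|_1$.*

*Proof.* (a) For light $i$ we always have $\delta_i^2\le\pi_i\le\frac54$. Hence $0\le\ln(2/\pi_i)\le(1+2\ell_i)\ln2\le2.1\,\ell_i$.

Over the light children, $\sum_j\delta_j^2\le\frac12$. Step 4 ensures that $\sum_j\pi_j\le1.01\sum_j(r_j+\delta_j^2)\le2$, and this bound also holds initially. Therefore
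$$a_i(\pi)=\mathbf 1[i\text{ light}]\,\frac{\ln(2/\pi_i)}{\ell_i}+\sum_{j\text{ light}}\frac{\delta_j^2\ln(2/\pi_j)+\pi_j}{\ell_j}\in[0,\ 2.1+1.05+2].$$

(b) Let $D=|m(G)-m(F)|$ and $\sigma=\|G-F\|_2$. The polynomial $1-3z^2+2z^3$ has derivative $-6z(1-z)$, and its second derivative is at most 6 in absolute value on $[0,1]$. Taylor's formula, the Cauchy–Schwarz inequality and $q(F)<D/\eta$ give
$$D\le6\sigma\sqrt{q(F)}+3\sigma^2\le6\sigma\sqrt{D/\eta}+3\sigma^2\le\frac D2+\frac{18\sigma^2}\eta+3\sigma^2 .$$
Rearranging proves the claim.

(c) The claim is trivial if $B=0$. Otherwise, a refreshed coordinate has $B\pi_i'=b_i+\delta_i^2B$. Put $s=\pi_i/\pi_i'$, so that $|s-1|>\kappa_i$. The refresh lowers $H_u$ by $\frac B{\ell_i}\pi_i'\,(s-1-\ln s)$. We have
$$s-1-\ln s\ge\frac{(s-1)^2}{2\max(1,s)}\ge\frac{\kappa_i}4|s-1| .$$
Since $\kappa_i/\ell_i=\eta$, summing over the refreshed coordinates proves the claim. ∎

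### 3.2 Running time

For Theorem 1.2, we need (6) only for integral $y$, and we use only forecasts supported on integral allocations. Each $F_v$ and $G_v$ is then described by $k$ numbers.

For this computation only, replace each internal node and its children by a binary tree. For each binary node, introduce one variable for each possible pair of masses in its two subtrees. Define a polytope $Q$ by the following constraints:

- The variables at each binary node form a probability distribution.
- Adjacent nodes agree on the law of the mass they share.
- The root has mass $k$.
- Masses of infinite cost have probability zero.

Sampling from the root down turns any $z\in Q$ into a forecast $\nu(z)$ with these marginals. Thus $Q$ is the convex hull of the 0/1 vectors that encode integral allocations of finite cost. It has $O(nk^2)$ variables, and dynamic programming optimizes linear functions over it.

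Algorithm 1 needs only the marginals $F_v$, which are linear in $z$. Moreover, $g(\nu(z),y)$ is a constant plus a sum of functions of the individual $y_v$. It therefore extends to a computable affine function $g_z$ on $Q$. This function satisfies $g_z(z)\le0$ and $|g_z|\le R$, where $R=\mathrm{poly}(n,k)\,W\ge\epsilon_t$.

Run the ellipsoid method in the affine hull of $Q$, whose dimension we denote by $D$. If the center is outside $Q$, cut with a violated constraint. If the center $z$ is in $Q$, record $g_z$ and keep the half-space $\{g_z\ge g_z(z)\}$. If $g_z$ is constant, it proves (6) by itself and we stop.

Suppose that some $z^*\in Q$ has $g_z(z^*)>\epsilon_t/2$ for every recorded $z$. Put $\gamma=\epsilon_t/(4R)$. All recorded functions are positive on $(1-\gamma)z^*+\gamma Q$, so this set is never cut. Its volume is at least $\gamma^D/D!$, because $Q$ contains a $D$-dimensional simplex with integer vertices. This becomes impossible after $\mathrm{poly}(n,k,\log(R/\epsilon_t))$ iterations.

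By the minimax theorem, some convex combination of the recorded functions is then at most $\epsilon_t/2$ on $Q$. The maximum over $Q$ is a convex function of the weights, and dynamic programming evaluates it together with a subgradient. A second run of the ellipsoid method therefore finds weights that satisfy (6).

To stop the mixture from growing, observe that the analysis uses $\Theta_t$ only through $x(\Theta_t)$ and the values of $\Phi(\Theta_t,\cdot)$ on integral allocations. These are determined by $O(nk)$ averages. By Carathéodory's theorem, implemented with Gaussian elimination, we can keep only $O(nk)$ states and preserve all of these averages.

The rounding of Proposition 2.2 takes $\mathrm{poly}(n,k)$ operations per step. This completes the proof of Theorem 1.2.

## 4 Discussion, lower bounds and open directions

### 4.1 Serving clients from a distance

Let $\mu\in\mathbb R_+^X$ be a demand of total mass at most $k$. Let $A(\mu,x)$ be the least cost of transporting $\mu$ to a vector $z\le x$ of the same mass. For a single client and an integral $x$, this is the distance to the nearest agent. Sums of such terms express, for example, the $k$-median cost of moving facilities.

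**Proposition 4.1.** *Both problems remain $O(\log^2n)$-competitive if each request may also contain a finite nonnegative combination of terms $A(\mu,x)$. For indivisible agents, the demands must be integral.*

*Proof.* On an HST, put $\tilde A(\mu,x)=\sum_uw_u\sum_{i\in\mathcal C(u)}(\mu_i-x_i)_+$. This is a request of the kind allowed in Theorem 3.1 and Proposition 2.2.

At least $(\mu_i-x_i)_+$ units of demand must leave the subtree of $i$. Greedy matching from the leaves up sends out exactly this amount, and it pays at most $4w_u$ for each unit matched at $u$. Hence the tree version $A_T$ of $A$ satisfies $\tilde A\le A_T\le4\tilde A$.

As in (2), we have $A\le A_T$, and the average of $A_T$ over the trees is at most $O(\log n)\,A$. Also, $A$ is convex in $x$. Now run the algorithms with $\tilde A$ in place of $A$. The offline assignment cost is multiplied by $O(\log n)$, and the offline movement by $O(\log^2n)$. ∎

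### 4.2 Lower bounds and deterministic teams

*Proof of Proposition 1.3.* With linear costs, metric allocation is fractional MTS, which is equivalent to randomized MTS [12, Section 2.1].

For indivisible agents, fix a point $\rho_0$. Given an MTS cost vector $a$, set $c_{\rho_0}(j)=\infty$ for $j<k-1$ and $c_{\rho_0}(j)=a_{\rho_0}(j-k+1)$ otherwise. At every other point, set $c_\rho(j)=a_\rho j$. These convex costs pin $k-1$ agents at $\rho_0$ and leave the last agent facing the given MTS instance.

By [6], randomized MTS has ratio $\Omega(\log n)$ on every metric and $\Omega(\log^2n)$ on some. By [12, Section 4.2], an MTS algorithm with $b$ random bits has ratio at least $(2n-1)/2^b$. The proposition follows. ∎

The same reduction shows that, under congestion, a deterministic team has ratio at least $2n-1$ however large it is. The advantage of large teams found in [12] does survive when congestion is measured coarsely.

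**Corollary 4.2.** *Let $\Gamma=NK<64n^3$. Suppose that the initial occupancies are multiples of $\Gamma$, and that all cost functions are linear between consecutive multiples of $\Gamma$. Then there is a deterministic $O(\log^2n)$-competitive algorithm for indivisible agents.*

*Proof.* Consider the instance with $k/\Gamma$ agents and costs $c(\Gamma\,\cdot)/\Gamma$. Its fractional optimum is at most $1/\Gamma$ times the original optimum. Lemma 2.1, Theorem 3.1 and Proposition 2.2 give $\Gamma$ integral trajectories whose average cost is at most $O(\log^2n)$ times this fractional optimum, plus a constant. Split the team into $\Gamma$ squads and let each squad follow one trajectory. By convexity, the team pays at most the sum of their costs. ∎

### 4.3 Conclusion and open directions

Convex congestion does not change the worst-case competitive ratio of metrical task systems, or the order of the number of random bits they need. Three questions remain open.

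1. On each individual metric, is the allocation ratio within a constant factor of the MTS ratio? Our results prove this for ultrametrics and for the worst-case metrics of [6].
2. Can the running time be made polynomial in $n$ and $\log k$?
3. For nonincreasing costs and indivisible agents, can the dynamic partitions of [16] be combined with our allocation rule to give an efficient $O(\log^2\min(n,k))$-competitive algorithm?
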